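\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lat}{\mathbb L}
\newcommand{\tiles}{\mathcal T}
\newcommand{\sq}{\square}
\newcommand{\co}[1]{\langle #1\rangle}
\newcommand{\ma}{\mathsf a}
\newcommand{\mb}{\mathsf b}
\newcommand{\mo}{\mathsf o}

\title{Undecidability of Positive Expansivity of Cellular Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A cellular automaton (CA) is positively expansive if every configuration can be recovered from its trace, that is, from the successive states of a fixed finite group of cells. Whether this property can be decided from the local rule is a long-standing question, so far answered only for algebraic classes of CA. We prove that it is undecidable, and in fact $\Sigma^0_1$-complete, for one-dimensional CA. On the way, we construct self-simulating positively expansive CA and prove that mortality is undecidable for positively expansive CA.
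\end{abstract}

\section*{Introduction}

Cellular automata are commonly classified by the way in which they propagate a perturbation. The most unstable class in K\r{u}rka's classification \cite{kurka} consists of the positively expansive ones, in which any difference between two configurations eventually shows up in a fixed finite window. An observer who records the trace of such a system on that window loses no information.

These CA exist only in dimension one \cite{sher}, where their dynamics is well understood: they are conjugate to onesided full shifts \cite{nasu}. How to recognize them has remained unknown. The decidability of expansivity appears in the problem lists of Kari \cite[Open Problem~7]{survey} and Boyle \cite[Section~19]{boyle}, and the question for positive expansivity is recalled in \cite{gnt,bgt}. The property is decidable for additive CA over finite abelian groups \cite{dfm}, and it never holds for group CA over nonabelian groups (see \cite{cdm}). On the negative side, the closest results concern reversible CA and one direction of propagation. Kari and Lukkarila proved that left expansivity is undecidable \cite{kl}, and Kopra that Lyapunov exponents are uncomputable \cite{kopra}. Reversible CA on at least two states are never positively expansive, so these results leave the question open.

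In this paper we prove that positive expansivity is undecidable (Theorem~\ref{t:main}). Our reduction resembles the control construction that Cervelle, Formenti and Guillon use for their Rice theorem on ultimate traces \cite[Section~5]{cfg}, itself based on \cite{nilp}. There, one layer acts as a shift for as long as a control layer shows no error, and falls back to a default rule afterwards. Which behavior ultimately prevails depends on the mortality of the control layer. In our reduction, the shift carries a bit away from the observer and the default rule brings it back.

Two obstacles arise. First, the control layer must itself be positively expansive. Thus it cannot have a spreading state, nor even an isolated signal, and the deterministic tile sets of \cite{nilp,luk4,zino} do not provide such a layer. We use self-simulation in the sense of \cite{gacs,drs,zino}, replacing the wires by Sierpi\'nski triangles of Ledrappier's rule \cite{ledr}. A grid is then obtained from a tree of simulations by equating cousins, a device known from tree automata with equality constraints (see \cite[Chapter~4]{tata}).

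Second, without a spreading state the fallback is not permanent. A bit could escape through infinitely many finite error-free regions, one after the other. To prevent this we use two controlled layers, one for each direction, which watch each other at alternating scales. A long run of a bit to the right then certifies an error-free region reaching well to the left of its starting point, and that region forces the bit back. Detecting remote errors along a single line goes back to Lukkarila's local immortality \cite{lukthesis}, and letting a particle travel on such a line to Kopra \cite{kopra}.
\smallskip

Section~\ref{s:defs} contains the definitions, and Section~\ref{s:sim} builds the control layer. Sections~\ref{s:control} to~\ref{s:drift} define and analyze the controlled layers. Section~\ref{s:undec} proves the main theorem. One proof from Section~\ref{s:sim} is given in the appendix.

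\section{Definitions}\label{s:defs}

Points of the plane are written $p=(x,t)$, with time going upwards. We use the maximum norm, and $\sq(p,\rho)$ is the closed square of center $p$ and radius $\rho$. For an interval $I$, we write $p\pm I$ for $\{(x\pm y,t)\mid y\in I\}$.

\paragraph{\em Cellular automata.}
A \emph{CA} on a finite alphabet $\mathcal A$ is a map $F:\mathcal A^\Z\to\mathcal A^\Z$ of the form $F(u)_x=f(u_{x-r},\ldots,u_{x+r})$. The \emph{diagram} of $u$ is the map $(x,t)\mapsto F^t(u)_x$ on $\Z\times\N$. The CA is \emph{positively expansive} if, for some $L$, any two diagrams that agree on $[-L,L]\times\N$ are equal.

\paragraph{\em Tilings.}
A \emph{tile set} is a finite set of Wang tiles. By compactness, it tiles $\Z^2$ if and only if it tiles $\N^2$. The proof of our main theorem uses only one external result.

\begin{theorem}[\cite{berger}]\label{t:berger}
The set of tile sets that do not tile $\Z^2$ is $\Sigma^0_1$-complete.
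\end{theorem}

\paragraph{\em Triangular rules.}
Let $\Lat=\Z^2\cup(\Z^2+(\frac12,\frac12))$. This lattice is generated by
\[v_1=(-\tfrac12,-\tfrac12),\qquad v_2=(\tfrac12,-\tfrac12),\qquad v_3=(0,1).\]
Put $f_1=v_2-v_1$, $f_2=v_3-v_1$ and $\co{a,b}=af_1+bf_2$. Then $\co{1,1}=-3v_1$, and $\Lat_0=\Z f_1+\Z f_2$ has index $3$ in $\Lat$.

A \emph{field} is a map $y$ from $\Lat$, or from a part of it, to a finite vector space over $\mathbb F_2$. A \emph{triangular rule} is an equation
\[\Delta y(p)=\Phi(y(p)),\qquad\text{where }\Delta y(p)=y(p+v_1)+y(p+v_2)+y(p+v_3)\]
and $\Phi$ is an arbitrary function. It determines each of the three values $y(p+v_i)$ from the two others and $y(p)$. We note two consequences.

First, call a triangle \emph{upright} if it stands on a horizontal base and its other sides are parallel to $v_3-v_1$ and $v_3-v_2$. A solution on an upright triangle is determined by its values at height less than $\frac32$ above the base.

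Second, the rule defines a CA, whose cell $x$ at time $t$ holds the values of $y$ in $[x,x+1[\,\times[t-1,t]$. This CA is positively expansive. Indeed, solving for $y(p+v_2)$ or $y(p+v_1)$ extends a known vertical half-strip to the right or to the left.

\section{Self-simulation}\label{s:sim}

In this section we fix a finite set $\Sigma$, a computable map $\iota:\Lat\to\Sigma$ and an even $q>0$ such that
\begin{equation}\label{e:toep}
\iota(2^qp)=\iota(p),\qquad \iota(p')=\iota(p)\ \text{ whenever } p\notin2^m\Lat\text{ and }p'-p\in2^{m+q}\Lat .
\end{equation}
We also fix an integer $C\ge1$, and put $c=1000$ and $C'=(C+1)c$. The \emph{zoom factor} $N$ is a sufficiently large power of $2^q$.

Given a nonempty tile set $\tiles$, we build a triangular rule together with local constraints. A solution that satisfies the constraints will carry one tile, draw the pattern $\iota$, and simulate two other such solutions at scale $N$. How large $N$ must be does not depend on $\tiles$.

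\paragraph{\em Wires.}
For a power of two $\lambda$, let $\Gamma_\lambda$ be the set of those $\co{a,b}$ such that the integers $a,b\in[0,\lambda[$ have no binary digit $1$ in common. These are the exponents of $(1+X+Y)^{\lambda-1}$ over $\mathbb F_2$. From $(1+X+Y)^\lambda=1+X^\lambda+Y^\lambda$ we get, for every field $u$,
\begin{equation}\label{e:frob}
u(p)+u(p+\lambda f_1)+u(p+\lambda f_2)=\sum_{z\in\Gamma_\lambda}\Delta u(p-v_1+z).
\end{equation}
The \emph{wire} of size $\lambda$ at $p$ is the set $p+v_1-\Gamma_\lambda$, and its \emph{corners} are $p$, $p-\lambda f_1$ and $p-\lambda f_2$. By the same identity, $\Delta$ maps the indicator of a wire to the indicator of its three corners.

\paragraph{\em Tracks and terms.}
Let $Q$ be the $\mathbb F_2$-space with basis $\delta_{\tau,p}$, where $\tau\in\tiles\sqcup\Sigma$ and $p\in\Lat/N^3\Lat$. We also identify $\Sigma$ with some subset of $Q$. A \emph{label} is a vector $\delta_{\tau,p}$ with $\tau\in\tiles$; it has \emph{tile} $\tau$ and \emph{phase} $p$.

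A state consists of $17$ tracks with values in $Q$. Three are called $\phi$, $\beta$ and $\psi$. The others form two \emph{banks} $\gamma\in\{1,2\}$. Each bank has a \emph{main track} $u^\gamma_0$ and six \emph{work tracks} $u^\gamma_{d,\eta}$, with $d\in\{1,2,3\}$ and $\eta\in\{0,1\}$.

We use one binary operation $*$ on $Q$. A \emph{term} is an expression $E(\phi,w)$, where $w$ is a track or a product $u^\gamma_{d,0}*u^\gamma_{d,1}$, and the \emph{table} $E:Q^2\to Q$ vanishes unless its first argument is a label. Below we give a finite list of sums of terms. The tables will depend on $N$ and $\tiles$, but the number of terms and their arguments will not.

Before specifying the tables, choose distinct elements $\nu_\emptyset$, $\nu_E$ and $\nu_{E,\phi}$ of $Q$, for all table symbols $E$ and labels $\phi$. This is possible for large $N$. Once the tables are specified, define $\nu_E*\phi$ to be $\nu_{E,\phi}$ if $\phi$ is a label and $\nu_\emptyset$ otherwise, define $\nu_{E,\phi}*w=E(\phi,w)$, and let all other products be $0$. Then
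\[E(\phi,w)=(\nu_E*\phi)*w .\]

\paragraph{\em The circuit.}
It follows that the whole list is evaluated by a circuit with four stages whose shape is independent of $N$ and $\tiles$. We use the following format. Each gate of stage $1$, $2$ or $3$ has a \emph{side} in $\{0,1\}$. Stage $1$ consists of the constants $\nu_E$ and of exactly one \emph{input gate} per track. The constants and the tracks $u^\gamma_{d,0}$ are on side $0$, and the other tracks are on side $1$.

A gate of a later stage is \emph{fed} by some gates of the previous stage. Its left input $l$ and right input $r$ are the sums of its feeders on sides $0$ and $1$. Its value is $l*r$, $l$ or $r$, according to its type. Stage $2$ computes the values $\nu_E*\phi$ and the arguments $w$, and stage $3$ computes the terms. Stage $4$ receives the sums as right inputs, and its gates have value $r$.

Stage $4$ has one \emph{output gate} per track, which computes the corresponding component of $\Phi$. Its other gates are \emph{probes}. There is one probe for each remaining expression of the list, and one \emph{cousin probe}, whose left and right inputs are copies of the tracks $u^1_0$ and $u^2_0$. We count stages modulo $4$, and declare that the output gate of a track feeds the input gate of that track.

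\paragraph{\em Layout.}
Number the gates $g$ by $n_g\in[1,m]$, and let $N=4^s$ with $s$ much larger than $m$. Put
\[a_g=4^{n_g}+\sum_{g''\text{ feeds }g}4^{n_{g''}},\qquad M_d=\sum_{g\text{ of stage }d}4^{n_g},\qquad H=\sum_{m<i<s}4^i .\]
Let $\mathbf e_d$ be $f_1$ for even $d$ and $f_2$ for odd $d$. Put
\[z_d=(M_d+M_{d+1})\mathbf e_{d+1}+H\mathbf e_d\quad(d=0,1),\qquad z_d=(M_d+M_{d+1})\mathbf e_{d+1}\quad(d=2,3).\]
These four vectors add up to $\frac{N-4}3\co{1,1}=(4-N)v_1$. Hence points $b_0,\ldots,b_4$ with $b_{d+1}=b_d+v_1-z_d$ satisfy $b_4=b_0+Nv_1$.

The \emph{position} of a gate $g$ of stage $d\in[1,4]$ is $p_g=b_d+a_g\mathbf e_d$. We choose $b_4$ so that the probe of the expression $\kappa$ defined below has position $0$. The other gates of stage $4$ then have nonzero positions, of norm less than $N/8$.

Let $(\lambda_0,\lambda_1,\lambda_2,\lambda_3)=(N,N/2,N/8,N/32)$, and let $P\in\Lat$ be a \emph{macrocell}.
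\begin{itemize}
\item If $g$ has stage $d\in[1,3]$, its wire in $P$ is the wire of size $\lambda_d$ at $NP+p_g$. Its \emph{sites} in $P$ are the three corners of that wire.
\item If $g$ has stage $4$, its only site in $P$ is $NP+p_g$. If it is an output gate, its wire in $P$ is the wire of size $N$ at $NP+p_g-Nv_1$. The corners of this wire are the sites of $g$ in the three macrocells $P-v_i$.
\end{itemize}
All wires and sites of $P$ lie in $\sq(NP,3N)$.

\begin{lemma}\label{l:layout}
Let $g$ be a gate with a wire and $g'$ a gate of the next stage. A site of $g'$ in $P'$ lies on the wire of $g$ in $P$ if and only if $P=P'$ and $g$ feeds $g'$.
\end{lemma}
\begin{proof}
Let $d\in[0,3]$ be the stage of $g$. The site lies on the wire if and only if $z+z'+N(P-P')\in\Gamma_{\lambda_d}$. Here $z=z_d+a_g\mathbf e_d-a_{g'}\mathbf e_{d+1}$, and $z'$ is $0$ or, if $d<3$, possibly some $\lambda_{d+1}f_i$.

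The coordinates of $z$ in the basis $(\mathbf e_d,\mathbf e_{d+1})$ are $a_g$ or $a_g+H$, and $M_d+M_{d+1}-a_{g'}$. Both coordinates of $z+z'$ are therefore integers in $[0,\lambda_d[$. As $3\nmid N$, the condition forces $P-P'\in\Lat_0$, and then $P=P'$.

The coordinates of $z$ are sums of distinct powers of $4$, so $z'$ adds a binary digit that neither of them uses. The only digit they can share is $4^{n_g}$. They share it exactly when it is absent from $a_{g'}$, that is, when $g$ does not feed $g'$.
\end{proof}

Fix a stage $d\in[1,3]$. Its wires in one macrocell lie in a single coset of $\Lat_0$, within a parallelogram of sides $\frac23Nf_1$ and $\frac23Nf_2$. Hence no set $\{p+v_1,p+v_2,p+v_3\}$ meets wires of stage $d$ of two different macrocells. Likewise, the sites of any given stage are all distinct.

\paragraph{\em Announcements.}
Call the points of $N^2\Lat$ \emph{singular}. By \eqref{e:toep}, the phase of any other point determines its value under $\iota$. The value at a singular point $Z$ will be announced, by the track $\beta$, throughout the \emph{inner square} $\sq(Z,C'N)$.

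Let $p_*$ be the position of the probe of the expression $\hat\beta$ defined below. Put $\mu=30C'N$ and $Z'=Z+p_*+\frac\mu3\co{1,1}$. Let $\nabla(Z)=\nabla_1\cup\nabla_2\cup\nabla_3$, where
\[\nabla_e=\{Z'+ev_1-\co{a,b}\mid a,b\in\N,\ a+b\le\mu-e\}.\]
This set contains the lattice points of $\sq(Z,2C'N)$. Its \emph{corners} $Z'$, $Z'-\mu f_1$ and $Z'-\mu f_2$ are sites of the probe of $\hat\beta$, in macrocells within $30C'$ of $Z/N$.

A direct count shows that $\Delta1_{\nabla_1}$ is the indicator of $\nabla_3$ together with the three corners. By the same count, $\Delta1_{\nabla_2}$ and $\Delta1_{\nabla_3}$ are supported in $\nabla_1$ and $\nabla_2$ respectively. So the support of $\Delta1_{\nabla(Z)}$ consists of the corners and of a subset $\nabla'(Z)$ of $\nabla(Z)$.

\paragraph{\em The rule.}
We now give the list. In it, $\phi=\delta_{\tau,p}$, and conditions on $p$ refer to this phase. The right-hand sides are $0$ in all cases that are not mentioned.
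\begin{itemize}
\item[(R1)] $\Delta\phi=\sum_i\delta_{\tau,p+v_i}$.
\item[(R2)] In each bank: if $p$ is a site of a gate of stage $d\le3$ and side $\eta$, then $\Delta u_{d,\eta}$ is the value of that gate on the input $u_0$ (for $d=1$) or on the inputs $u_{d-1,0},u_{d-1,1}$ (for $d>1$). If $p$ is a site of an output gate, then $\Delta u_0=u_{3,1}$.
\item[(R3)] $\Delta\beta=\beta$ on the sets $\nabla'(Z)$, and $\Delta\beta=u^1_{3,1}$ at the corners of the sets $\nabla(Z)$.
\item[(R4)] If $\beta\in\Sigma$, then $\Delta\psi$ is the sum of the $\delta_{\beta,p+v_i}$ such that $p+v_i$ is in an inner square.
\end{itemize}
The \emph{mark} $\kappa$ is $\iota(p)$ if $p$ is not singular. It is $u^1_{3,1}$ if $p$ is singular, values outside $\Sigma$ being replaced by a fixed letter. When $p$ is within $30C'$ of a point $Z\in N\Lat$, the expression $\hat\beta$ is $\iota(Z)$ if $Z$ is not singular, and $\beta$ if it is.

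Each of the following constraints says that some sums of terms vanish.
\begin{itemize}
\item[(C1)] $u^\gamma_{d,\eta}=0$ if $p$ is on no wire of stage $d$.
\item[(C2)] At the points $NP+p_g$, where $g$ is the input gate of $\phi$, each $u^\gamma_0$ is a label whose phase is congruent to $P$ modulo $N^2\Lat$. Its tile may be placed to the right of $\tau$ if $\gamma=1$, and above $\tau$ if $\gamma=2$.
\item[(C3)] $u^1_{3,1}=u^2_{3,0}$ at the sites of the cousin probe.
\item[(C4)] In the inner squares, $\beta\in\Sigma$ and $\psi=\delta_{\beta,p}$. Moreover $\beta=u^1_{3,1}$ at their centers, and at the sites of the probe of $\hat\beta$ that they contain.
\item[(C5)] $u^\gamma_{3,1}=0$ at the sites of the probes of the expressions in (C1)--(C5).
\end{itemize}
A point $z$ is an \emph{error} of a field unless it satisfies (C1)--(C5), carries a label $\phi(z)=\delta_{\tau,p}$, and has $\phi(z+v_i)=\delta_{\tau,p+v_i}$ for $i=1,2,3$.

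\paragraph{\em Decoding.}
For a field $y$, let $D^\gamma y(P)$ be the state whose track with input gate $g$ has value $u^\gamma_0(NP+p_g)$. We say that $y$ is \emph{tidy} on a region if, on that region, it satisfies (C1) and $\phi(p)=\delta_{\tau,p}$ for a constant tile $\tau$.

\begin{lemma}\label{l:decode}
Let $y$ be a tidy solution on $\sq(NP,10N)$, and let $U=D^\gamma y$.
\begin{enumerate}
\item At the sites in $P$, bank $\gamma$ presents to every gate the inputs that it has when the circuit is evaluated on $U(P)$. On the wires of stage $d$ in $P$, the track $u^\gamma_{d,\eta}$ is the sum of the wires of side $\eta$, weighted by the values of their gates.
\item $U$ satisfies the rule at $P$.
\item If $y$ is a tidy solution without error on $\sq(NP,20N)$, then $P$ is not an error of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Restrict $u^\gamma_{d,\eta}$ to the wires of stage $d$ in $P$. By (C1) and the remark after Lemma~\ref{l:layout}, the image of this finitely supported field under $\Delta$ is supported on the sites in $P$, where it is given by (R2).

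For each gate $g$ of side $\eta$, subtract its wire, weighted by the value that (R2) gives at the site $NP+p_g-\lambda_d\mathbf e_{d+1}$. The remainder $w$ is finitely supported. The support of $\Delta w$ lies on the line $NP+b_d+\mathbb R\mathbf e_d$, which contains all the other sites. But the Newton polygon of a nonzero multiple of $1+X+Y$ has nonempty interior, so $w=0$.

Thus each gate has the same value at its three sites, and the work tracks are the corresponding sums of wires. For input gates these values form $U(P)$. Lemma~\ref{l:layout} gives the claim for the following stages.

2. Let $g$ and $g'$ be the output and input gates of a track. Apply \eqref{e:frob} to $u^\gamma_0$, with $\lambda=N$ and $p=N(P+v_1)+p_{g'}$. The left-hand side is the corresponding track of $\Delta U(P)$. The site of an output gate in $P'$ occurs on the right-hand side exactly when its wire in $P'$ contains $NP+p_{g'}$. By Lemma~\ref{l:layout}, only the site of $g$ in $P$ occurs. By item~1, it contributes the required component of $\Phi(U(P))$.

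3. Item 1 and (C5) show that $U(P)$ satisfies (C1)--(C5). By (C2), the macrocells $P$ and $P+v_i$ carry labels whose phases are correct modulo $N^2\Lat$. Both sides of (R1) for $U$ at $P$ are then sums of three basis vectors with distinct phases modulo $N^2\Lat$. Matching them gives the condition on neighboring labels.
\end{proof}

\begin{proposition}\label{p:global}
If $\tiles$ tiles the plane, then the rule has a solution on $\Lat$ without error, in which every point $p$ has phase $p$ and mark $\iota(p)$. Otherwise, the squares on which a solution has no error have bounded size.
\end{proposition}
\begin{proof}
Let $\tau:\N^2\to\tiles$ be a tiling. Let $\mathcal K_{a,b}$ be the set of fields such that:
\begin{itemize}
\item $\phi(p)=\delta_{\tau(a,b),p}$ and $\kappa(p)=\iota(p)$ for all $p$;
\item $\beta=\iota(Z)$ on each $\nabla(Z)$, and $\beta=0$ elsewhere;
\item $\psi(p)=\delta_{\beta(p),p}$ on the inner squares, and $\psi=0$ elsewhere.
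\end{itemize}
This set is compact and nonempty.

Given $U^1\in\mathcal K_{a+1,b}$ and $U^2\in\mathcal K_{a,b+1}$, we define their \emph{encoding}. Its tracks $\phi,\beta,\psi$ are those prescribed for $\mathcal K_{a,b}$. Its track $u^\gamma_0$ is the sum, over all $P$, of the wires of the output gates in $P$, weighted by the tracks of $U^\gamma(P)$. Its work tracks are the sums of the wires of the relevant stage and side, weighted by the values of the gates on $U^\gamma(P)$.

By Lemma~\ref{l:layout}, all gates receive their intended inputs. The mark at a singular point $NP$ is $\iota(P)=\iota(NP)$, so the encoding belongs to $\mathcal K_{a,b}$. By compactness, there is a family $y^{a,b}\in\mathcal K_{a,b}$ in which each member encodes its two successors.

These fields satisfy (R1), (R3), (R4), the equations of the work tracks, (C1), (C2) and (C4) by construction. They satisfy (C3), because the track $u^2_0$ of $y^{a+1,b}$ and the track $u^1_0$ of $y^{a,b+1}$ are built in the same way from $y^{a+1,b+1}$.

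A violation can therefore occur only at a site $p=NP+p_g$ of an output gate or of a probe in (C5). It implies a violation at $P$ in one of the two successors. Since $\|p_g\|<N/8$, repeating this step leads to a violation at $0$. This is impossible, as $p_g\notin N\Lat$ for these gates. Hence $y^{0,0}$ is the required solution.

Conversely, if there are arbitrarily large squares without error, compactness gives a solution $y$ on $\Lat$ without error. After a translation it is tidy. By Lemma~\ref{l:decode}, its \emph{children} $D^1y$ and $D^2y$ are again solutions without error, and we can repeat the process.

The phases of the children are correct modulo $N^2\Lat$, so $D^2D^1y$ and $D^1D^2y$ are translates of grandchildren of $y$. By (C3) they are equal. Thus, up to translation, a descendant of $y$ depends only on the numbers $a$ and $b$ of times that each child was chosen. By (C2), placing its tile at $(a,b)$ gives a tiling of $\N^2$.
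\end{proof}

Being an error is a local property. With Theorem~\ref{t:berger}, this gives a first undecidability result.

\begin{corollary}
Given a positively expansive CA and a finite set of words, it is undecidable whether some diagram avoids these words in all its rows.
\end{corollary}

\paragraph{\em Origins.}
We also need to know what a finite region without error reveals about a solution. Fix a rounding map $[\cdot]:\mathbb R^2\to\Lat$ that fixes $\Lat$, commutes with translations by $\Lat$, and moves points by at most $1$.

\begin{definition}[Origin]
For a field $y$ and $\theta\in\Lat$, put $y_0=y(\cdot-\theta)$ and $y_{m+1}=D^1y_m$. We call $\theta$ an \emph{$n$-origin at $p\in\Lat$} if, for each $m\le n$, the phase of $y_m$ at $P=[(p+\theta)/N^m]$ is $P$.
\end{definition}

In particular, $y$ then has phase $p+\theta$ at $p$. Adding $N^mz$ to $\theta$ translates $y_m$ by $z$. By induction, the $n$-origins at a point, if there are any, form a coset of $N^{n+3}\Lat$.

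The next proposition is proved in the appendix. Its second item says that the pattern $\iota$ outlives the region in which it was checked. Its third item says that the pattern is correct up to the boundary of that region.

\begin{proposition}\label{p:local}
Let $y$ be a solution on an upper half-plane, without error on a bounded convex subset $\Omega$. There is $\theta\in\Lat$ with the following properties, for all $n\in\N$ and $z\in\Lat$.
\begin{enumerate}
\item If $\sq(z,cN^n)\subset\Omega$, then $\theta$ is an $n$-origin at $z$.
\item Suppose that $\Omega$ contains the $cN^n$-neighborhood of a horizontal segment, and that $z$ is in the upright triangle on this segment. Then $\theta$ is an $n$-origin at $z$, and $\kappa(z)=\iota(z+\theta)$ unless $z+\theta\in N^{n+2}\Lat$.
\item Suppose that $\Omega$ contains $\sq(z,cN^2)$ and a square $\sq(z',\rho)$ with $\rho\ge cN^n$ and $\|z-z'\|\le C\rho$. Then $\kappa(z)=\iota(z+\theta)$ unless $z+\theta\in N^{n+2}\Lat$.
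\end{enumerate}
\end{proposition}

\section{Control}\label{s:control}

We fix the constants
\[\Lambda=2^7,\qquad K=2^{20},\qquad\alpha=K^5,\qquad R=2^{12}\alpha,\qquad C=50\alpha K .\]
The zoom factor $N$ is large with respect to all of them, and $r_0=2cN^2$. We use the coordinates
\[X=\frac x{\alpha R},\qquad T=\frac tR,\qquad i=\frac{T-X}2,\qquad k=\frac{T+X}2 .\]
Lines of constant $i$ have velocity $\alpha$, and lines of constant $k$ have velocity $-\alpha$.

\paragraph{\em The pattern.}
At a point of $\Lat$, the \emph{level} of $i$ is the largest even $j\in\Z$ with $i\in K^j\Z$. The \emph{level} of $k$ is the largest odd $j\in\Z$ with $k\in K^j\Z$. The level of $0$ is $\infty$. A number $w$ is \emph{open for level $j$} if
\[w\notin K^{j-3}\Z\qquad\text{or}\qquad w\in\ ]0,\Lambda K^j[\ +K^{j+1}\Z ,\]
and it is open for level $\infty$ if $w\neq0$. Let $\Sigma=\{\ma,\mb,\mo\}$. We put $\iota=\ma$ if $k$ is open for the level of $i$, and $\iota=\mb$ if $i$ is open for the level of $k$. We also put $\iota(0)=\ma$, and $\iota=\mo$ in all remaining cases.

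The coordinate of higher level is never open for the level of the other one, so $\iota$ is well defined. It is invariant under multiplication by $K^2$. Let $j$ be the lower of the two levels at a nonzero point. If the other level is at least $j+5$, then the coordinate of level $j$ is open for it. Hence $\iota$ is determined by $i$ and $k$ modulo $K^{j+7}$, and \eqref{e:toep} holds for some multiple $q$ of $40$.

\paragraph{\em Layers.}
The CA $F_\tiles$ has five layers, $Y$, $O_A$, $O_B$, $A$ and $B$. We describe $Y$, $O_A$ and $A$. The layers $O_B$ and $B$ are their \emph{mirror images}: one exchanges $A$ with $B$, left with right, $i$ with $k$, $\ma$ with $\mb$, and even levels with odd levels. Every statement below has a mirror image, with the same proof.

The control layer $Y$ is the CA of the triangular rule of Section~\ref{s:sim}. We read it with a delay: its state at time $t$ holds the solution $y$ at time $t-3r_0$. The marks and errors of $y$ in $\sq((x,t),2r_0)$ are then local functions of the configuration at time $t$. A point $p\in\Z\times\N$ is \emph{dirty} if $\sq(p,2r_0)$ contains an error.

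\paragraph{\em Detectors.}
The layer $O=O_A$ has two binary tracks, with velocities $\omega_1=1$ and $\omega_2=4\alpha$. Let $\tilde O(p)$ be $(O_2(p)+1,O_1(p)+1)$ if $p$ is dirty, and $O(p)$ otherwise. The rule is
\begin{equation}\label{e:O}
O_n(p+(\omega_n,1))=\tilde O_n(p)+O_n(p+(40\alpha,0)),\qquad n=1,2 .
\end{equation}
A point is \emph{quiet} if it is not dirty and $O$ vanishes there. A point $p$ is \emph{trusted} (for $A$) if all points of $p+[0,50\alpha]$ are quiet.

\paragraph{\em Rails.}
The phase of $y$ at a point gives it coordinates $i$ and $k$ modulo $K^3$. Its \emph{box} is the unit square of these coordinates with \emph{corner} $(\lfloor i\rfloor,\lfloor k\rfloor)$. The mark of the box is the mark of $y$ at the corner.

An \emph{$A$-point} is a point with $i\in K^2\Z+\frac12$. A \emph{$B$-point} is a point with $k\in K^3\Z+\frac12$. A point without a label is neither. An $A$-point $p$ is
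\begin{itemize}
\item \emph{watched} if its box has mark $\ma$;
\item \emph{on a rail} if it is watched or $k\notin\Z$;
\item \emph{held} if it is on a rail and trusted, $A$ vanishes on $p-[2\alpha,30\alpha]$, and, in case $p$ is watched, $B$ vanishes on $p-[1,100\alpha]$.
\end{itemize}

The layer $A$ has three binary tracks: the \emph{rider} $r$, the \emph{service track} $s$ and the \emph{echo} $e$. Their velocities are $\omega_r=\alpha$, $\omega_s=-3\alpha$ and $\omega_e=-20\alpha$. If $A(p)=(r,s,e)$, put
\[\tilde A(p)=\begin{cases}(r,s,e)&\text{if $p$ is held,}\\(e+1,s,r+1)&\text{if $p$ is on a rail but not held,}\\(s,r,e)&\text{otherwise.}\end{cases}\]
The rule and its mirror image are, for $n\in\{r,s,e\}$,
\begin{align}
A_n(p+(\omega_n,1))&=\tilde A_n(p)+A_n(p-(40\alpha,0)),\label{e:A}\\
B_n(p+(-\omega_n,1))&=\tilde B_n(p)+B_n(p+(40\alpha,0)).\label{e:B}
\end{align}
This defines $F_\tiles$, effectively from $\tiles$. A bit of $A$ is shifted to the right as long as it is held, and otherwise it goes to the left. The last term of \eqref{e:A} also copies every bit far to the right.

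\begin{lemma}\label{l:sep}
A trusted watched $A$-point and a watched $B$-point are more than $1000\alpha$ apart.
\end{lemma}
\begin{proof}
Otherwise they lie in a square without error, so their phases are consistent, and their coordinates $i$ and $k$ differ by at most $1000\alpha/R<\frac12$. As the first has $i\in\Z+\frac12$ and the second has $k\in\Z+\frac12$, they are in the same box. That box would have both marks $\ma$ and $\mb$.
\end{proof}

\section{Echoes}\label{s:echo}

In this section and the next one, we fix a diagram of $F_\tiles$. The \emph{wedge} of the segment from $(x_0,t_0)$ to $(x_0+\alpha d,t_0+d)$ is the triangle
\[\{(x_0+\alpha s-w,\ t_0+s)\mid 0\le w\le\min((\alpha-1)s,\ 3\alpha(d-s))\}.\]
Its \emph{thick wedge} is the $r_0$-neighborhood of its wedge.

\begin{lemma}\label{l:wedge}
If the points $p+s(\alpha,1)$ are trusted for $0\le s<d$, where $d\ge1$, then the thick wedge of the segment from $p$ to $p+d(\alpha,1)$ contains no error.
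\end{lemma}
\begin{proof}
Dirtiness has radius $2r_0$, so it suffices to show that the integer points $z$ in the wedge of the first $d-1$ steps are quiet. We use induction on the depth $w$. Points with $-50\alpha\le w\le0$ are quiet by hypothesis.

Let $z$ have positive depth, and put $z'=z-(1,1)$. The points $z'$, $z'+(40\alpha,0)$, $z+(4\alpha,1)$ and $z+(40\alpha,0)$ have smaller depth, and each lies in the wedge or has $-50\alpha\le w\le0$. They are quiet, so \eqref{e:O} gives $O_1(z)=0$ and $\tilde O_2(z)=0$. Hence $z$ is not dirty, and $O_2(z)=0$.
\end{proof}

A wedge lies to the right of its starting point, which is not enough for us. We now show that the layer $B$ certifies a region on the left as well.

\begin{definition}[Ride]
A \emph{ride} from $P$ to $P'=P+d(\alpha,1)$, with $d\ge1$, is a segment whose points $P+s(\alpha,1)$, $0\le s<d$, are held watched $A$-points. Its \emph{length} is $d/R$. Put
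\[\ell_j=\Lambda K^{j+1},\qquad g_j=4\Lambda K^j .\]
For $j\ge2$, a ride is \emph{$j$-long} if its length is at least $\ell_j$. For $j\in\{0,1\}$, every ride is $j$-long.
\end{definition}

We use even $j$ for $A$, and odd $j$ in the mirror image. Let $\rho_j=Rg_j/100+cN^2$, and let $n_j$ be the largest $n$ with $cN^n\le\rho_j$. Points of $N^m\Lat$ have coordinates $i,k$ in $\frac{N^m}{4\alpha R}\Z$. Since $N^{n_j+2}>N\rho_j/c$, points of $N^{n_j+2}\Lat$ have coordinates in $K^{j+4}\Z$.

\begin{proposition}\label{p:zone}
Let $j\ge0$ be even. Consider a $j$-long ride from $P$ to $P'$, of length at most $\ell_{j+2}$. Define its \emph{zone} by
\[X(P)-\ell_j/2\le X\le X(P')-g_j,\qquad T(P')-2\le T\le T(P)+K^3\ell_j .\]
There is $\theta\in\Lat$ with the following properties, where the coordinates $i,k$ of a point $z$ are taken to be those of $z+\theta$.
\begin{enumerate}
\item The ride lies on a line $i=i_0+\frac12$. Either $i_0\in K^{j+4}\Z$, or $i_0$ has level $j+2$ and the ride lies in one of the \emph{bands} $k\in[0,\Lambda K^{j+2}]+K^{j+3}\Z$.
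\item At every $z\in\Lat$ in the zone, $\theta$ is an $n_j$-origin, and $\kappa(z)=\iota(z+\theta)$ unless $i\in K^{j+4}\Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\ell=\ell_j$ and $g=g_j=4\ell/K$. Let $\Omega$ be the thick wedge of the ride, and let $\theta$ be given by Proposition~\ref{p:local}. It agrees with the phases along the ride, so $i_0\in K^2\Z$.

\emph{Step 1: segments in a wedge.} Consider the wedge of a segment of length at most $\ell$, ending at $(X_1,T_1)$. Let $\xi$ be an $X$-value of this segment at distance at least $g$ from both ends. The inequalities defining the wedge show that it contains the $(Rg/100)$-neighborhood of the horizontal segment
\begin{equation}\label{e:seg}
|X-\xi|\le g/100,\qquad T=T_1-(X_1-\xi)/2 .
\end{equation}
So the thick wedge contains its $\rho_j$-neighborhood. The upright triangle on \eqref{e:seg} has height $3\alpha g/100>K^3\ell$ in the coordinate $T$.

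\emph{Step 2: item 1.} Let $z$ be the corner of a box of the ride. Then $\Omega$ contains $\sq(z,cN^2)$. It also contains a square of radius $\rho_j$ centered within $C\rho_j$ of $z$, by Step~1 if $j\ge2$ and by the choice of $r_0$ if $j<2$. Suppose $i_0\notin K^{j+4}\Z$. Proposition~\ref{p:local}(3) gives $\iota(z+\theta)=\ma$, so the boxes of the ride correspond to consecutive integers that are open for the level of $i_0$.

For a level at most $j$, which requires $j\ge2$, there are fewer than $\ell$ consecutive open integers. For level $j+2$, a run of open integers outside the bands has fewer than $K^{j-1}$ elements, and there is no such run if $j<2$. This proves item~1.

If $j<2$, the whole zone lies within distance $N$ of $P$, and item~2 follows from Proposition~\ref{p:local}(2). Assume now $j\ge2$. Step~1, applied to subsegments of length $\ell$, and Proposition~\ref{p:local}(2) give item~2 for $X\ge X(P)+g$. It remains to treat the left part of the zone.

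\emph{Step 3: echoes cannot be cancelled.} Let $a_t$ be the abscissa of the ride at time $t$. Since its points are held and watched, $B$ vanishes on $[a_t-100\alpha,a_t[$ until the ride ends. Say that time $t$ \emph{rings at} $x\le a_t-50\alpha$ if, in row $t$,
\[\tilde B_e(x)=1,\qquad B_e=0\text{ on }]x,a_t[,\qquad B=0\text{ on }[x+10\alpha,a_t[ .\]
These conditions remain true if we replace $x$ by the largest abscissa up to $a_t-50\alpha$ where $\tilde B_e=1$. Then $\tilde B=0$ on $[x+10\alpha,a_t-50\alpha]$, because $B=0$ and $\tilde B_e=0$ imply $\tilde B=0$.

Suppose the ride is still held at time $t+1$. By \eqref{e:B}, row $t+1$ has $B_e=1$ at $x'=x+20\alpha$, so $x'<a_{t+1}-100\alpha$. By \eqref{e:B} again, this row has $B=(0,0,1)$ at $x'$ and $B=0$ on $]x',a_{t+1}[$. In each of the three cases defining $\tilde B$, the value $(0,0,1)$ is fixed. So time $t+1$ rings at $x'$.

The distance to the ride decreases by at least $19\alpha$ at each step. Hence, if time $t$ rings at $x$, the ride ends within $(a_t-x)/(19\alpha)$ steps.

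\emph{Step 4: a transversal line.} Choose $k_1$ of level $j+1$ with $K^{j+1}\le k_1-k(P)\le3K^{j+1}$. Let $b_t$ be the point of the line $k=k_1+\frac12$ at time $t$. Let $t_*$ be the time at which it lies $80\alpha$ to the left of the ride. We consider the times $t=t_*+d$ with $0\le d\le\frac23R\ell$.

At these times the ride has more than $R\ell/4$ steps to go, and $b_t$ is within $2\alpha R\ell$ of it. By Step~3, \emph{none of these times rings at $b_t$ or to its right}.

We claim that if $b_s$ is held (for $B$) for $t_*\le s<t$, then $b_t$ is on a rail, and no other point of $b_t+[0,30\alpha]$ is. A large square around $b_t$ has no error, and its phases are given by $\theta$. So $b_t$ is the only $B$-point in this interval. It remains to check that its box has mark $\mb$ when $i(b_t)$ is an integer $i_0+d'$. In that case $0<d'\le d/R+1<\ell$.

Let $\Omega'$ be the mirror thick wedge of the segment from $b_{t_*}$ to $b_t$. It has no error by Lemma~\ref{l:wedge}. Let $\theta'$ be given by Proposition~\ref{p:local} for $\Omega'$. Both $\Omega$ and $\Omega'$ contain the square
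\begin{equation}\label{e:common}
\sq\big(b_{t_*}+(-2d,d/2),\ d/10+r_0\big).
\end{equation}
Let $\rho=d/10+cN^2$, and let $n$ be the largest integer with $cN^n\le\rho$. By Proposition~\ref{p:local}(1), $\theta'\equiv\theta$ modulo $N^{n+3}\Lat$.

Let $z$ be the corner of the box of $b_t$. Both $K^{j+2}$ and $N^{n+2}/(4\alpha R)$ are powers of two larger than $d'$, and the first divides $i_0$. So the second does not divide $i_0+d'$, and $z+\theta\notin N^{n+2}\Lat$. Proposition~\ref{p:local}(3) for $\Omega'$ and \eqref{e:toep} give $\kappa(z)=\iota(z+\theta)$. This is $\mb$, because $i_0+d'$ is open for level $j+1$. The claim is proved.

\emph{Step 5: the transversal line is held.} In row $t$, measure offsets to the right of $b_t$, and consider only points strictly left of the ride. We prove by induction that $b_t$ is held and that
\begin{equation}\label{e:inv}
B_r(b_t)=0,\qquad B_r=B_s=0\text{ at offsets}\ge6\alpha,\qquad B_e=0\text{ at offsets}\ge23\alpha .
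\end{equation}
Condition \eqref{e:inv} holds at $t_*$, since $B$ vanishes on $[a_t-100\alpha,a_t[$.

Assume \eqref{e:inv} at time $t$, and that the earlier points are held. By Step~4, $b_t$ is on a rail. If it were not held, we would have $\tilde B_e(b_t)=1$. At the other offsets below $23\alpha$ we have $\tilde B_e=B_e$. Time $t$ would then ring at the largest offset in $[0,23\alpha[$ where $\tilde B_e=1$, which is excluded.

So $b_t$ is held, and therefore $B=0$ at all offsets at least $2\alpha$. Up to abscissa $a_t-50\alpha$, we also have $\tilde B=0$ at these offsets, since time $t$ does not ring there. Now \eqref{e:B} gives \eqref{e:inv} at time $t+1$ to the left of $a_{t+1}-100\alpha$. Between this abscissa and the ride, $B$ vanishes anyway.

\emph{Step 6: conclusion.} Take $d=\lfloor\frac23R\ell\rfloor$, and $\Omega'$, $\theta'$ as above. By \eqref{e:common}, $\theta'\equiv\theta$ modulo $N^{n_j+3}\Lat$. The $X$-values of the transversal segment include $[X(P)-\ell/2-g,\ X(P)+2g]$. The mirror image of Step~1 and Proposition~\ref{p:local}(2) give item~2 in the rest of the zone.
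\end{proof}

\section{Drift}\label{s:drift}

\begin{definition}[Path]
A \emph{step} is a move by $(\alpha,1)$. A \emph{leap} is a move by an integer vector $(x,t)$ with $t\ge0$ and $x\le-\alpha(t+2)$. A \emph{path} is a sequence of points of $\Z\times\N$ joined by steps and leaps, such that every point between two consecutive steps is a held $A$-point. The \emph{rides of a path} are the maximal rides formed by its steps.
\end{definition}

A step keeps $i$ fixed and increases $k$ by $1/R$. A leap increases $i$ and decreases $k$ by at least $1/R$. We shall use the following consequence.
\begin{quote}
$(*)$ If a path starts with $k\le k_0$ and later exceeds $k_0$, the first move that does so is a step from a held point, unless it is the first move of the path.
\end{quote}
We measure progress by the \emph{height}
\[h=X+\epsilon T=2k-(1-\epsilon)T=(1-\epsilon)X+2\epsilon k,\qquad\text{where }\epsilon=\frac1{32K^2}.\]

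\begin{lemma}\label{l:base}
Along a finite path without rides, $h$ increases by at most $3$.
\end{lemma}
\begin{proof}
Up to the first held point $p$, the coordinate $k$ increases by at most $1/R$, by $(*)$. So $h$ increases by at most $2/R$.

The square $\sq(p,2r_0)$ has no error, and we use the coordinates given by its phases. A held point with integer $k$ is watched, so a step from it would be a ride. By $(*)$, we have $k\le k(p)+1$, and hence $h\le h(p)+2$, up to and including the first point outside $\sq(p,r_0)$. At that point, $T$ has increased or $X$ has decreased by at least $r_0/(\alpha R)$, so $h\le h(p)-1$. We repeat the argument from there.
\end{proof}

\begin{proposition}\label{p:drift}
For every even $j\ge0$, finite paths have the following properties.
\begin{itemize}
\item[$(\mathrm{Gap}_j)$] If a path has exactly one $j$-long ride, and begins or ends with it, then $h$ increases by at most $g_j$ along the rest of the path.
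\item[$(\mathrm{Gain}_j)$] If a path has a $j$-long ride, and no ride of length greater than $\ell_{j+2}$, then $h$ increases along it by at most $\ell_{j+2}+g_{j+2}$.
\end{itemize}
\end{proposition}
\begin{proof}
Lemma~\ref{l:base} gives $(\mathrm{Gap}_0)$. To deduce $(\mathrm{Gap}_{j+2})$ from $(\mathrm{Gain}_j)$, shorten the long ride, at the free end of the path, to length exactly $\ell_{j+2}$. It then accounts for an increase of $h$ by at least $\ell_{j+2}$.

It remains to deduce $(\mathrm{Gain}_j)$ from $(\mathrm{Gap}_j)$. We say ``long'' for ``$j$-long'', and write
\[\ell=\ell_j,\qquad g=4\ell/K,\qquad G=K\ell,\qquad S=K^{j+3}=2^{13}G,\qquad\ell'=\ell_{j+2}=2^7S .\]
The bands have width $G$ and period $S$, and $g_{j+2}=4G$.

Let $P$ be the start of a long ride. The \emph{cluster} of $P$ is the part of the path from $P$ until just before the first point with $X<X(P)-\ell/4$, or until the end of the path if there is none. We claim that, in the cluster,
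\begin{equation}\label{e:cluster}
k\le k(P)+2\ell'\qquad\text{and}\qquad X\le X(P)+\ell'+2G+4g .
\end{equation}
As $T=2k-X$, the first bound gives $T\le T(P)+5\ell'$. Since $k$ grows by at most $1/R$ per move, it suffices to prove \eqref{e:cluster} on the initial part of the cluster where $T\le T(P)+6\ell'$. We work in that part.

\emph{Step 1: a common origin.} The zones of all long rides starting in this part reach time $T(P)+7\ell'$. Each of these rides after the first starts at some $X\ge X(P)-\ell/4$. By $(\mathrm{Gap}_j)$, it starts at most $g$ to the right of the end of the previous one.

By induction, the $X$-ranges of the zones met so far cover the interval from $X(P)-\ell/2$ to $X(P')-g$, where $P'$ is the end of the latest long ride. The value $\ell/4$ to the left of the start of the next long ride lies well inside this interval, and inside the next $X$-range. So the next zone shares a lattice point with an earlier one. The vectors $\theta$ of Proposition~\ref{p:zone} are therefore all congruent modulo $N^{n_j+3}\Lat$, and we may use a single one. From now on, $i$ and $k$ refer to it.

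Call a line $i\in K^{j+4}\Z+\frac12$ \emph{exceptional}. In our part of the path, $i$ grows by less than $4\ell'<K^{j+4}$, and it grows at every leap. So the path meets at most one exceptional line, in a single run of steps. Once such a run has passed an integer value of $k$, all its held points are watched. It therefore increases $k$ and $X$ by at most $\ell'+2$. All long rides outside this run lie in bands.

\emph{Step 2: barriers.} Call the lines $k\in S/2+S\Z$ \emph{barriers}. Such a value of $k$ is not open for any even level at most $j+2$. Let $z$ be a held point of the path on a barrier, but not on an exceptional line. It is not in a long ride. Let $P'$ be the end of the last long ride before it. We show that
\begin{equation}\label{e:barrier}
k(z)\le k(P')+200G .
\end{equation}
Suppose $X(z)\le X(P')-2g$. Then $z$ and the corner of its box lie in the zones met so far. By Proposition~\ref{p:zone}, the phase at $z$ is given by $\theta$, and the box does not have mark $\ma$. As $k(z)$ is an integer, $z$ is not on a rail, a contradiction.

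So $X(z)>X(P')-2g$. By $(\mathrm{Gap}_j)$ we also have $h(z)\le h(P')+g$. Hence $T(z)-T(P')<3g/\epsilon=384G$ and $X(z)-X(P')\le g$. Since $k=(T+X)/2$, this gives \eqref{e:barrier}.

\emph{Step 3: proof of \eqref{e:cluster}.} Let $P_1$ be the start of a long ride in a band $[k_0,k_0+G]$. Follow the path from $P_1$ for as long as it avoids the exceptional line. Until it passes the barrier $k_0+S/2$, its long rides end with $k\le k_0+G$. As $201G<S/2$, it never passes this barrier, by $(*)$ and \eqref{e:barrier}.

Since $i$ does not decrease, these long rides end with $X\le X(P_1)+G$. With $(\mathrm{Gap}_j)$ we obtain, on this piece of the path,
\begin{equation}\label{e:piece}
k\le k(P_1)+S\qquad\text{and}\qquad X\le X(P_1)+G+g .
\end{equation}

We apply \eqref{e:piece} from $P$ up to the exceptional run, unless $P$ is in that run. The run adds at most $\ell'+2$ to both bounds. From its end to the next long ride, $X$ exceeds the resulting bound by at most $g$, by $(\mathrm{Gap}_j)$. On the same stretch, $k$ exceeds its bound by at most $2S$, by $(*)$ and \eqref{e:barrier}. From that ride on, we apply \eqref{e:piece} again. Altogether, $k$ increases by at most $\ell'+4S+2$, and $X$ by at most $\ell'+2G+3g+2$. This proves \eqref{e:cluster}.

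\emph{Step 4: adding up clusters.} If the path leaves the cluster, it does so by a leap. The point reached has $X<X(P)-\ell/4$ and $k\le k(P)+2\ell'$. Its height is therefore at most
\[h(P)-(1-\epsilon)\ell/4+4\epsilon\ell'=h(P)-(1-\epsilon)\ell/4+\ell/8<h(P)-g .\]
By $(\mathrm{Gap}_j)$, the next long ride starts at height at most $h(P)$. We begin a new cluster there.

Thus the heights at which successive clusters begin do not increase. Inside a cluster, $h$ increases by at most $\ell'+2G+4g+5\epsilon\ell'$. It increases by at most $g$ before the first long ride, and by at most $g$ after the last one. The total is less than $\ell'+4G$, which is $(\mathrm{Gain}_j)$.
\end{proof}

\begin{corollary}\label{c:drift}
If $\tiles$ does not tile the plane, then $x\to-\infty$ along every infinite path.
\end{corollary}
\begin{proof}
By Lemma~\ref{l:wedge} and Proposition~\ref{p:global}, rides have bounded length. If the path has a ride, take the largest even $j$ for which it has a $j$-long one. Then $h$ is bounded above by $(\mathrm{Gain}_j)$. If it has none, $h$ is bounded above by Lemma~\ref{l:base}. This gives the result when $T\to\infty$. Otherwise, all but finitely many moves are leaps, and the result is clear.
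\end{proof}

\section{Undecidability}\label{s:undec}

\paragraph{\em Dependencies.}
Fix the diagrams of $Y$, $O_A$ and $O_B$. They determine which points are trusted, watched or on a rail. We read \eqref{e:A} as an equation for $A(p)$, by inverting the permutation that maps $A(p)$ to $\tilde A(p)$. We read \eqref{e:B}, taken at $p'=p-(40\alpha,0)$, as an equation for $B(p)$. The values then depend on one another as follows.
\begin{itemize}
\item $A(p)$ depends on $A$ at the points $p+(\omega_n,1)$, at $p-(40\alpha,0)$, and on $p-[2\alpha,30\alpha]$. If $p$ is a trusted watched $A$-point, it also depends on $B$ on $p-[1,100\alpha]$.
\item $B(p)$ depends on $B$ at the points $p'+(-\omega_n,1)$, at $p'$, and on $p'+[2\alpha,30\alpha]$. If $p'$ is a trusted watched $B$-point, it also depends on $A$ on $p'+[1,100\alpha]$.
\end{itemize}

\begin{lemma}\label{l:dep}
Every dependency of $B$ on $B$ moves at least $10\alpha$ to the left. Every chain of dependencies from a value of $A$ to the next value of $A$ is a leap, except for the direct dependency on $A_r(p+(\alpha,1))$, which is a step.
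\end{lemma}
\begin{proof}
Only the chains through $B$ need an argument. Such a chain starts at a trusted watched $A$-point $p$. It ends in $p'+[1,100\alpha]$, for some watched $B$-point $p'$. The list shows that $p'-p=(x,t)$ satisfies $t\ge0$ and $x\le-20\alpha t$. By Lemma~\ref{l:sep}, $x<-1000\alpha$. Hence $x+100\alpha\le-\alpha(t+2)$.
\end{proof}

\begin{lemma}\label{l:exp}
If $\tiles$ does not tile the plane, then $F_\tiles$ is positively expansive.
\end{lemma}
\begin{proof}
Take two diagrams that agree on $[-100\alpha,100\alpha]\times\N$. Their layers $Y$ are equal, since $Y$ is autonomous and positively expansive. Equation \eqref{e:O} determines $O_A(p+(40\alpha,0))$ from values further left, and $O_A(p)$ from values further right. So the layers $O_A$ are equal, and likewise the layers $O_B$.

Suppose that $A$ or $B$ differs somewhere to the right of the window. Every value that differs depends on another value that differs, so there is an infinite chain of differences. It stays to the right of the window, because no dependency moves by more than $100\alpha$. By Lemma~\ref{l:dep}, it visits $A$ infinitely often.

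We choose the chain as follows when it is at a difference in track $n$ of $A(p)$. If the two diagrams use different permutations at $p$, we go to a difference in one of the two intervals that decide whether $p$ is held. Otherwise, let $n'$ be the track to which the common permutation sends track $n$. Then $\tilde A_{n'}(p)$ differs, and we go to a difference in track $n'$ given by \eqref{e:A}.

A step arrives in track $r$, and track $r$ is sent to itself only at held points. By Lemma~\ref{l:dep}, the visits of the chain to $A$ therefore form an infinite path of the first diagram. This path stays to the right of the window, which contradicts Corollary~\ref{c:drift}. The mirror argument excludes differences to the left of the window.
\end{proof}

\begin{lemma}\label{l:nonexp}
If $\tiles$ tiles the plane, then $F_\tiles$ is not positively expansive.
\end{lemma}
\begin{proof}
Put the solution of Proposition~\ref{p:global} on the layer $Y$, and $0$ on the other layers. This is a diagram, since no point is dirty and every point on a rail is held. All boxes with $\lfloor i\rfloor=0$ have mark $\ma$. So all integer points of the line $i=\frac12$, that is $x=\alpha(t-R)$, are trusted watched $A$-points.

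Keep $Y$, $O_A$ and $O_B$ fixed. Call a row of $(A,B)$ \emph{loaded} if $A=B=0$ strictly left of this line and $A_r=1$ on it. We claim that every loaded row at time $t+1$ is the image of a loaded row at time $t$.

Set $A=B=0$ at time $t$ strictly left of the line. The equations for these values involve only values strictly left of the line; for $B$, this uses Lemma~\ref{l:sep}. They are satisfied, as in the zero diagram. By Lemma~\ref{l:dep}, every chain of dependencies inside row $t$ gets to the left of the line after finitely many moves. So the remaining equations define the rest of row $t$ by recursion. The point of the line is held, and \eqref{e:A} gives $A_r=1$ there. This proves the claim.

By compactness, there is a diagram all of whose rows are loaded. It differs from the first diagram, but agrees with it wherever $x<-\alpha R$. Translating both diagrams to the right defeats any given window.
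\end{proof}

\begin{theorem}\label{t:main}
The following problem is undecidable, and more precisely $\Sigma^0_1$-complete.
\begin{quote}
{\normalfont\textbf{Instance:}} a one-dimensional CA $F$.\\
{\normalfont\textbf{Question:}} is $F$ positively expansive?
\end{quote}
\end{theorem}
\begin{proof}
By compactness, $F$ is positively expansive if and only if there are $L$ and $n$ such that the values of a diagram on $[-L,L]\times[0,n]$ determine its values at $(\pm(L+1),0)$. This can be checked for given $L$ and $n$, so the problem is in $\Sigma^0_1$. It is $\Sigma^0_1$-hard by Theorem~\ref{t:berger} and Lemmas~\ref{l:exp} and~\ref{l:nonexp}.
\end{proof}

\begin{corollary}
No computable function of the local rule bounds, for all positively expansive CA, the size of a pair $(L,n)$ as above. It is undecidable whether a CA is topologically conjugate to a onesided subshift, and whether it is conjugate to a onesided full shift.
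\end{corollary}
\begin{proof}
A computable bound would decide positive expansivity. A CA conjugate to a onesided subshift is positively expansive, and every positively expansive CA on $\mathcal A^\Z$ is conjugate to a onesided full shift \cite{nasu}.
\end{proof}

\section{Conclusions}

We have obtained two results. Positively expansive CA can simulate themselves and check tilings, although they admit no isolated signal. And, with such a CA as a control layer, the domino problem reduces to positive expansivity. In terms of traces, no algorithm can tell whether some trace of a CA determines its configurations.

The alphabet of $F_\tiles$ grows with $\tiles$. The Rice theorem of \cite{cfg} holds over two letters thanks to an ungrouping operation, and it is natural to ask for the same here. This would require an ungrouping that is positively expansive on the badly encoded configurations as well, which we do not have.

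Our proof also uses both directions of propagation in an essential way, since each controlled layer is checked by the other one. It says nothing about CA on the onesided configuration space $\mathcal A^\N$, for which we leave the question open.

\appendix
\section{Origins}

Tidiness, unlike the absence of errors, is preserved by the rule.

\begin{lemma}\label{l:persist}
Let $y$ be a solution on an upright triangle $\mathcal D$, tidy up to height $100N$ above its base. Then $y$ is tidy on $\mathcal D'=\{p\mid\sq(p,20N)\subset\mathcal D\}$.
\end{lemma}
\begin{proof}
Equation (R1) is a triangular rule for $\phi$ alone, and $p\mapsto\delta_{\tau,p}$ solves it. So $\phi$ is correct on all of $\mathcal D$.

Fix a bank and an input gate. Sampling $u_0$ at each of the three sites of this gate gives three fields on the upright triangle $\{P\mid\sq(NP,10N)\subset\mathcal D\}$. Lemma~\ref{l:layout} applies to all three sites. So the computation in the proof of Lemma~\ref{l:decode}(2) shows that the three fields have the same image under $\Delta$, namely the value of $\Delta u_0$ at the site of the corresponding output gate. This uses only the correctness of $\phi$. The three fields agree near the base by Lemma~\ref{l:decode}(1). Hence they agree everywhere.

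Now build work tracks from the sampled states, as weighted sums of wires. By Lemma~\ref{l:layout} and the agreement just proved, they satisfy their equations (R2) on $\mathcal D'$, for the actual tracks $\phi$ and $u_0$. They coincide with the work tracks of $y$ near the base of $\mathcal D'$, by Lemma~\ref{l:decode}(1). So they coincide with them on all of $\mathcal D'$, and (C1) holds there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
1. We choose $\theta$ so that, for every $m$, the field $y_m$ is a tidy solution without error on
\[\Omega_m=\{P\in\Lat\mid\sq(N^mP,30N^m)\subset\Omega+\theta\}.\]
In a convex region without error, any two lattice points at distance at least $3$ from the boundary are joined by moves $\pm v_i$ inside the region. So they have the same tile, and the same difference between phase and position. This gives $\theta$ for $m=0$.

Assume the property up to $m$. By Lemma~\ref{l:decode}, $y_{m+1}$ is a solution without error at all $P$ with $\sq(N^{m+1}P,25N^{m+1})\subset\Omega+\theta$. On $\Omega_{m+1}$, its phase therefore differs from the position by a constant, which lies in $N^2\Lat$ by (C2). We remove this constant by adding an element of $N^{m+3}\Lat$ to $\theta$. This preserves the property for $y_0,\ldots,y_m$. As $\Omega$ is bounded, only finitely many $m$ matter. Item~1 follows. From now on we translate $y$ so that $\theta=0$.

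2. Lower the segment by $100N^n$ and extend it by $200N^n$ at both ends. Let $\mathcal D_0$ be the upright triangle on the result, and put $\mathcal D_{m+1}=\{P\mid\sq(NP,30N)\subset\mathcal D_m\}$.

For $m<n$, the part of $\mathcal D_m$ up to height $100N$ lies in $\Omega_m$. By induction, using Lemmas~\ref{l:persist} and~\ref{l:decode}, $y_m$ is a tidy solution on $\sq(NP,10N)$ for every $P\in\mathcal D_{m+1}$, and $y_{m+1}$ is a solution on $\mathcal D_{m+1}$. The phases of $y_n$ are correct near the base of $\mathcal D_n$, and hence on all of $\mathcal D_n$, by (R1).

Since $\sq(z,100N^n)\subset\mathcal D_0$, all this applies around $z/N^m$ for every $m\le n$. Thus $0$ is an $n$-origin at $z$.

If $z\notin N^{n+2}\Lat$, let $s\le n$ be the least integer such that $z/N^s$ is not singular. The probe of $\kappa$ has position $0$. By Lemma~\ref{l:decode}(1), the mark of $y_m$ at $z/N^m$ is therefore the mark of $y_{m+1}$ at $z/N^{m+1}$, for every $m<s$. Hence $\kappa(z)=\iota(z/N^s)=\iota(z)$.

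3. Let $z\notin N^{n+2}\Lat$, define $s$ as above, and put $Z_m=z/N^m$. The case $s=0$ is clear. Otherwise, $Z_0,\ldots,Z_{s-1}$ are singular, and $Z_s\in N\Lat$ is not.

Let $w=[c(z'-z)/\rho]$, so that $\|w\|\le Cc+1$. By convexity, $\Omega$ contains $\sq(z+rw,(c-1)r)$ for all real $r\in[0,N^n]$. So $\Omega_m$ contains the lattice points of $\sq(Z_m+rw,900r)$ for $1\le r\le N^{n-m}$.

If $p$ and the three points $p+v_i$ lie in an inner square and are not errors, then (R4) and (C4) give
\[\sum_i\delta_{\beta(p+v_i),p+v_i}=\sum_i\delta_{\beta(p),p+v_i},\]
so $\beta(p+v_i)=\beta(p)$ for each $i$. Write $\beta_m$ and $\hat\beta_m$ for the values of $\beta$ and $\hat\beta$ in $y_m$. For $m<s$, it follows that $\beta_m$ is constant along the segment from $Z_m+w$ to $Z_m+Nw$, and from there to the site $N(Z_{m+1}+w)+p_*$. By (C4) and Lemma~\ref{l:decode}(1),
\[\beta_m(Z_m+w)=\hat\beta_{m+1}(Z_{m+1}+w).\]
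Since $\|w\|\le30C'$, the right-hand side is $\beta_{m+1}(Z_{m+1}+w)$ if $m+1<s$, and $\iota(Z_s)$ if $m+1=s$.

Finally, $\sq(z,cN^2)$ has no error, so $\kappa(z)=\beta_0(z)=\beta_0(z+w)$. Therefore $\kappa(z)=\iota(Z_s)=\iota(z)$.
\end{proof}

\end{document}
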